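\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{rmk}[teo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Lat}{\mathbb L}
\newcommand{\W}{\mathcal W}
\newcommand{\h}{\mathcal H}
\newcommand{\e}{\epsilon}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{\bf The Brownian Web: The Sharp Tail Condition and Beyond}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that coalescing lattice random walks with step $\xi$ converge to the Brownian web in the path topology if and only if $E\xi=0$ and $y^3P(|\xi|>y)\to0$. We also find the scaling limit, as a set of curves, for two-sided power tails of every index $\alpha\in(2,3]$. It is a Brownian web whose paths may begin with several instantaneous jumps. The number of jumps changes at $\alpha=3,\,9/4,\,27/13,\dots$, and at each of these values the limit is described by a Poisson cascade.
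\end{abstract}

\section*{Introduction}

From each point $(x,n)$ of a space-time lattice draw an arrow to $(x+\xi_{x,n},n+1)$, where the $\xi_{x,n}$ are independent copies of a random variable $\xi$. Following the arrows from every point produces a collection of coalescing random walks. For the simple random walk, Fontes, Isopi, Newman and Ravishankar \cite{FINR1,FINR2} showed that this collection, with space divided by $N$ and time by $N^2$, converges to the Brownian web.

A single path has a Brownian limit whenever $\xi$ has mean zero and finite variance. The whole collection needs more. A box of size $N\times N^2$ contains $N^3$ arrows, each of which begins a path, and one arrow with length of order $N$ spoils equicontinuity. This suggests the condition $y^3P(|\xi|>y)\to0$.

A similar count suggests what happens when the condition fails. Suppose long arrows have density $q=N^{-\alpha}$. Coalescing walkers injected at rate $\lambda$ reach a density of order $\lambda^{1/3}$. So long arrows that are the second such arrow on some path have density $q^{4/3}$, third ones have density $q^{13/9}$, and so on. Comparison with $N^{-3}$ gives the thresholds
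\[
\alpha_k=\frac{2}{1-3^{-k}},\qquad \alpha_1=3,\quad \alpha_2=\frac94,\quad \alpha_3=\frac{27}{13},\quad\dots,\quad \alpha_k\downarrow2 .
\]

We prove both predictions, working in discrete time. The results are:
\begin{itemize}
\item[(1)] a convergence criterion that allows crossing paths and dependent arrows (Theorem~\ref{crit}), and from it the necessary and sufficient condition for coalescing random walks to converge to the Brownian web (Theorem~\ref{sharp});
\item[(2)] the scaling limit for every tail index $2<\alpha\le3$, including all the thresholds (Theorem~\ref{phase}). The limits, which we call \emph{decorated webs}, are constructed in Section~1.
\end{itemize}

The Brownian web goes back to Arratia \cite{A} and T\'oth and Werner \cite{TW}; see \cite{SSS} for a survey. Newman, Ravishankar and Sun \cite{NRS} proved convergence of nonsimple walks under a fifth moment. Belhaouari, Mountford, Sun and Valle \cite{BMSV} reduced this to a moment of order $3+\e$. By counting long arrows, they also showed that tightness fails if $E[|\xi|^3/\log^{b}(2+|\xi|)]=\infty$ for some $b>1$. To our knowledge these were the best results, and the recent work \cite{SSY} on the Brownian net also assumes $3+\e$ moments. Berestycki, Garban and Sen \cite{BGS} need only finite variance, in a weaker topology that does not detect the jumps studied here.

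The idea of proving tightness by following the decay of the density through a geometric sequence of scales is due to \cite{BMSV}. What we add is a version that loses only a constant factor and applies to sparse sets of starting points, so that it can be iterated. Our two-walk and density estimates, and the treatment of finitely many walks, follow \cite{NRS}. The space of curves is that of Aizenman and Burchard \cite{AB}; see also \cite{FS} for spaces of paths with jumps.

\section{Decorated Webs: Construction}

We first recall the spaces of \cite{FINR1}. Put $\Phi(x,t)=\tanh x/(1+|t|)$. Let $(\bar\R^2,\rho)$ be the compactification of the plane given by $(x,t)\mapsto(\Phi(x,t),\tanh t)$, with the maximum metric on the image. A path $f\in\Pi$ has a starting time $s_f\in[-\infty,\infty]$ and values in $[-\infty,\infty]$, and $\Phi(f(t),t)$ is continuous. Extending paths by a constant before their starting times, set
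\[
d(f,g)=\sup_t|\Phi(f(t),t)-\Phi(g(t),t)|\vee|\tanh s_f-\tanh s_g| .
\]
Let $\h$ be the space of compact subsets of $\Pi$, with the Hausdorff metric.

The Brownian web $\W$ with variance $\sigma^2$ is the $\h$-valued random variable with the following properties \cite{FINR1,FINR2}. From each deterministic $z\in\R^2$ there is almost surely a unique path $\pi_z$. These paths are coalescing Brownian motions with variance $\sigma^2$, and $\W$ is the closure of $\{\pi_z:z\in\Q^2\}$. It follows that $\W$ contains a path from every point, and the constant paths $\pm\infty$ from every time. Compactness also gives:
\begin{itemize}
\item[(W)] If $z$ is deterministic or independent of $\W$, then almost surely any sequence of paths of $\W$ whose starting points tend to $z$ converges to $\pi_z$.
\end{itemize}

To accommodate jumps we use \emph{curves}. These are continuous maps $[0,1]\to\bar\R^2$, with the distance
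\[
d_F(\gamma,\gamma')=\inf_\varphi\sup_u\rho\big(\gamma(u),\gamma'(\varphi(u))\big),
\]
where $\varphi$ runs over increasing homeomorphisms of $[0,1]$ and curves at distance zero are identified. Let $\h_F$ be the space of compact sets of curves, with the Hausdorff metric. The map from a path to its graph is continuous from $d$ to $d_F$, so we may also regard elements of $\h$ as elements of $\h_F$.

For a path $\pi$ starting at $(x_k,s)$, let $[x_0,\dots,x_{k-1}]\star\pi$ be the curve that moves horizontally, at time $s$, from $x_0$ to $x_1$, then to $x_2$, and so on to $x_k$, and then follows $\pi$. Define $\W_0=\W$ and
\[
\W_k=\{[x_0,\dots,x_{k-1}]\star\pi:\ \pi\in\W,\ x_i\in[-\infty,\infty]\}.
\]
This set is compact, being a continuous image of $[-\infty,\infty]^k\times\W$.

The limits at the thresholds involve one constant. Start web paths from an independent Poisson process of intensity $\ell$ in $\{t<0\}$. The points they occupy at time $0$ have density
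\begin{equation}\label{theta}
\theta\ell^{1/3},\qquad \theta=(3/\sigma^2)^{1/3}\,\Gamma(2/3)/\Gamma(1/3),
\end{equation}
a formula found in \cite{DA}. Indeed, $(0,x)$ is unoccupied exactly when no Poisson point lies between the two dual paths \cite[Section 2.3]{SSS} from its endpoints. Their distance is a Brownian motion of variance $2\sigma^2$ absorbed at $0$. By the Feynman--Kac formula, the probability $u(x)$ of this event is the bounded solution of $\sigma^2u''=\ell xu$, $u(0)=1$. Thus $u(x)=\mathrm{Ai}((\ell/\sigma^2)^{1/3}x)/\mathrm{Ai}(0)$, and the density is $-u'(0)$.

Fix $\alpha>2$ and $c_\pm>0$, and let
\[
\nu(dy)=\alpha\,(c_+1_{y>0}+c_-1_{y<0})\,|y|^{-1-\alpha}dy .
\]
A \emph{pattern} of length $i$ is a finite union $U$ of products of $i$ intervals, each possibly unbounded but at positive distance from $0$. Its sections $U_y=\{u:(u,y)\in U\}$ form a finite family of patterns of length $i-1$. There are two patterns of length $0$, the empty one and the full one, and $\Theta_0$ gives them the values $0$ and $1$. For $i\ge1$ define
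\begin{equation}\label{rec}
\Lambda_i(U)=\int\Theta_{i-1}(U_y)\,\nu(dy),\qquad \Theta_i(U)=\theta\,\Lambda_i(U)^{1/3}.
\end{equation}

\begin{prop}\label{casc}
For each $k\ge1$ there is a locally finite random set $H\subset\R^2\times(\R\setminus\{0\})^k$ such that, for disjoint bounded rectangles $Q_j$ and patterns $U^j$ of length $k$,
\begin{equation}\label{void}
P\Big(H\cap\bigcup_{j\le p}(Q_j\times U^j)=\emptyset\Big)=\exp\Big(-\sum_{j\le p}|Q_j|\,\Lambda_k(U^j)\Big).
\end{equation}
\end{prop}

\pf{Proposition~\ref{casc}}
We use a cascade of the type introduced by Ruelle \cite{Ru}. Let $\kappa(dm)=\theta m^{-4/3}dm/(3\Gamma(2/3))$ on $(0,\infty)$, so that $\int(1-e^{-m\ell})\kappa(dm)=\theta\ell^{1/3}$. Let $G_1(m)$ be a Poisson process of intensity $m\nu$. For $i\ge2$, take a Poisson process of pairs $(y,m')$ of intensity $m\,\nu\otimes\kappa$, and let $G_i(m)$ be the union of the sets $G_{i-1}(m')\times\{y\}$, sampled independently. By induction, $G_i(m)\cap U$ is finite, and it is empty with probability $e^{-m\Lambda_i(U)}$. Define $H$ in the same way as $G_k$, except that the outermost Poisson process has an additional coordinate $z\in\R^2$, with Lebesgue measure in place of the factor $m$. The same computation gives (\ref{void}). \qed

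Take $H$ independent of $\W$. For $h=(z,u)$ with $z=(x_k,t)$, put $\gamma_h=[x_0,\dots,x_{k-1}]\star\pi_z$, where $x_i-x_{i-1}=u_i$. Define
\[
\W_k^*=\hbox{the closure of }\{\gamma_h:h\in H\}.
\]
For $k=1$, the set $H$ is simply a Poisson process of intensity $dz\,\nu(du)$.

\begin{rmk}\label{incl}\rm
Almost surely $\W_{k-1}\subset\W_k^*\subset\W_k$. For the first inclusion, note that $\nu$ has infinite mass near $0$. By (\ref{void}), $H$ therefore has points with $u_1$ arbitrarily small and the other coordinates in any given open set, and (W) applies. Both inclusions are strict. Indeed, among the curves that begin with $k$ segments of alternating directions, longer than $\e$ and lying in a large bounded region, $\W_{k-1}$ contains none, $\W_k^*$ a finite positive number, and $\W_k$ infinitely many.
\end{rmk}

\section{Convergence to the Brownian Web}

Fix $a\in\R$ and call the points of $\Lat=\{(x,n):n\in\Z,\ x\in an+\Z\}$ \emph{sites}. The arrow with \emph{tail} $(x,n)$ has \emph{head} $(x+\xi_{x,n},n+1)$, where $\xi_{x,n}\in a+\Z$. For now we assume only that the rows $(\xi_{an+j,n})_{j\in\Z}$, $n\in\Z$, are i.i.d.\ stationary sequences with a nonconstant integrable marginal $\xi$. Write $q(y)=P(|\xi|>y)$.

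A \emph{lattice path} starts at a site and follows the arrows, with linear interpolation. Let $X_N$ be the closure in $\Pi$ of the set of lattice paths rescaled by $(x,n)\mapsto(x/N,n/N^2)$. Since $E|\xi|<\infty$, only finitely many arrows meet any bounded region, so $X_N$ is compact by the Arzel\`a--Ascoli theorem. For $z=(x,t)$, let $\pi_z^N$ be the rescaled path from the site nearest to $xN$ at time $\lceil tN^2\rceil$.

Suppose that $E\xi=0$ and $\sigma^2=E\xi^2<\infty$. Our conditions concern finitely many paths, the speed of coalescence, and the tail of one step.
\begin{itemize}
\item[$(I_1)$] Any finitely many of the paths $\pi^N_z$, $z\in\Q^2$, converge jointly in distribution to the corresponding $\pi_z$.
\item[$(C_1)$] The paths from $(0,0)$ and $(1,0)$ are distinct at time $n$ with probability at most $C/\sqrt{n+1}$.
\item[$(J_k)$] $y^{\alpha_{k+1}}q(y)\to0$ as $y\to\infty$.
\end{itemize}
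Under $(I_1)$, Skorokhod's theorem lets us realize the $X_N$ and $\W$ on one probability space so that $\pi_z^N\to\pi_z$ almost surely for all $z\in\Q^2$. (For each $N$, sample the arrows from their conditional law given these paths.) We call any such coupling \emph{admissible}.

\begin{teo}\label{crit}
Assume $(I_1)$, $(C_1)$ and $(J_k)$ for some $k\ge0$. In every admissible coupling,
\[
\sup_{\pi\in\W}d(\pi,X_N)\to0\quad\hbox{and}\quad\sup_{f\in X_N}d_F(f,\W_k)\to0\qquad\hbox{in probability.}
\]
If $k=0$, then $d_F$ may be replaced by $d$, so that $X_N$ converges in distribution to $\W$ in $\h$.
\end{teo}

The proof uses two lemmas, and we first collect some estimates. Let $M_n$ be the largest displacement of a walk during $n$ steps. Then
\begin{equation}\label{max}
P(M_n>3y)\le nq(y)+(n\sigma^2/y^2)^2 .
\end{equation}
Indeed, if no step exceeds $y$, the walk first leaves $[-y,y]$ at a point of $[-2y,2y]$ and must then move by more than $y$ again. Apply Kolmogorov's inequality twice.

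A random set of sites or arrows is \emph{stationary} if its joint law with the arrows is invariant under translations by $\Lat$. It is \emph{adapted} if its part up to time $n$ is determined by the arrows with heads at times at most $n$. Its intensity $\lambda(\cdot)$ is the probability that it contains the origin, or the arrow from the origin. We use the mass transport identity $\sum_zE\,m(0,z)=\sum_zE\,m(z,0)$ for translation invariant $m\ge0$. In particular, a map that commutes with translations cannot increase intensity.

Let $Z^n$ be the set of sites reached by a path started $n$ steps earlier. A site has on average one ancestor $n$ steps back, hence finitely many. The leftmost ancestor has not merged with its left neighbor. So $(C_1)$ and mass transport give
\begin{equation}\label{dens}
\lambda(Z^n)\le C/\sqrt{n+1}.
\end{equation}
If $A$ is stationary, the set $F(A)$ of all sites on paths from $A$ therefore satisfies
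\begin{equation}\label{flow}
\lambda(F(A))\le\inf_n\big(n\lambda(A)+C/\sqrt{n+1}\big)\le C'\lambda(A)^{1/3}.
\end{equation}

Now put $\beta=\alpha_{k+1}\in(2,3]$ and $\eta_N=\sup_{y\ge\sqrt N}y^\beta q(y)$, which tends to $0$. Fix $\e,\delta\in(0,1/2)$ and let $r$ satisfy $\delta N^2\le2^r<2\delta N^2$. Let $\omega$ be uniform on $\{0,\dots,2^r-1\}$ and independent of the arrows. In the next lemma, sets may also depend on the time grid $\omega+2^r\Z$, which is translated along with the arrows and is known from the outset.

\begin{lem}\label{chain}
Let $N$ be large, and let $A$ be a stationary adapted set of sites with $\lambda(A)\le\lambda$, where $0<\lambda\le1$. There is a stationary adapted set $B$ of arrows with the following properties.
\begin{itemize}
\item[(a)] For $n\le2^r$, if the first $n$ arrows of a path from $A$ are not in $B$, then the path stays within $\e N$ of its initial position during these $n$ steps.
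\item[(b)] With $C_\e$ independent of $N$, $\delta$ and $\lambda$,
\[
E\big[1+|\xi_{0,0}|/N;\ \hbox{the arrow from the origin is in }B\big]\le C_\e\big(\eta_N\lambda^{1/3}N^{-\beta}+\sqrt\delta\,N^{-3}\big).
\]
\end{itemize}
\end{lem}

\pf{Lemma~\ref{chain}}
Consider a path that starts from $A$ at time $s$. For $0\le j\le r$, let $t_j$ be the first time in $\omega+2^j\Z$ that is at least $s+2^j-1$. Then $t_0=s$ and $0<t_{j+1}-t_j\le3\cdot2^j$. Call the site of the path at time $t_j$ a \emph{$j$-checkpoint}. The $j$-checkpoints form an adapted set. It is an image of $A$, and it lies in $Z^{2^j-1}$ at times in $\omega+2^j\Z$. So its intensity is at most
\[
\lambda_j=C\min(\lambda,2^{-3j/2}).
\]
Define the real number $j_*$ by $2^{j_*}=\lambda^{-2/3}$, and set
\[
y_j=c_0\,\e N\big(2^{-|j-j_*|/12}+2^{-(r-j)/16}\big),
\]
where the absolute constant $c_0$ is small enough that $\sum_{j=0}^ry_j\le\e N$. If the path from a $j$-checkpoint moves further than $y_j$ from it within $3\cdot2^j$ steps, put into $B$ the arrow with which it first does so. Then $B$ is stationary and adapted, and (a) follows by adding the displacements between successive checkpoints.

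Let $M$ be the largest displacement in the $3\cdot2^j$ steps after a $j$-checkpoint. It is independent of the past, and the selected arrow has length at most $2M$. Since $y_j\ge c_0\e N^{7/8}$, (\ref{max}) gives
\[
P(M>y)\le C(\eta_N2^jy^{-\beta}+4^jy^{-4})\qquad\hbox{for }y\ge y_j .
\]
Integrating this tail and using $y_j\le N$, we see that $E[1+2M/N;M>y_j]$ obeys the same bound at $y=y_j$, with a larger constant. By mass transport, the left side of (b) is at most
\[
C\sum_{j=0}^r\lambda_j\big(\eta_N2^jy_j^{-\beta}+4^jy_j^{-4}\big).
\]
For the first terms, use $2^j\lambda_j\le C\lambda^{1/3}2^{-|j-j_*|/2}$ and $y_j^{-\beta}\le C_\e N^{-\beta}2^{|j-j_*|/4}$. Their sum is at most $C_\e\eta_N\lambda^{1/3}N^{-\beta}$. For the second terms, use $4^j\lambda_j\le C2^{j/2}$ and $y_j^{-4}\le C_\e N^{-4}2^{(r-j)/4}$. Their sum is at most $C_\e2^{r/2}N^{-4}$, and $2^{r/2}\le\sqrt{2\delta}\,N$. \qed

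Call a rescaled lattice path $f$ \emph{$\e$-tame} if at most $k$ of its steps can be designated \emph{exceptional} in such a way that:
\begin{itemize}
\item they all end within time $\e$ of the start of $f$;
\item $\tanh f$ oscillates by at most $\e$ before the first of them and between any two consecutive ones;
\item the part of $f$ after the last of them (all of $f$ if there is none) is within $d$-distance $\e$ of $\W$.
\end{itemize}

\begin{lem}\label{tame}
Under the hypotheses of Theorem~\ref{crit}, for all $\e,T>0$, the probability that every rescaled lattice path starting at a time in $[-T,T]$ is $\e$-tame tends to $1$.
\end{lem}

\pf{Lemma~\ref{tame}}
We may assume $\e<1/2$, and it suffices to prove $C\e$-tameness for an absolute constant $C$. Choose $L\ge T$ with $2/(1+L)\le\e$, so that also $1-\tanh L\le\e$. Let $\delta<\e/2$ be rational and put $\delta'=2^r/N^2\in[\delta,2\delta)$.

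\emph{The beginning of a path.} Let $A_0=\Lat$. Given $A_i$, let $B_{i+1}$ be the set supplied by Lemma~\ref{chain}, and let $A_{i+1}$ be its set of heads. The numbers $e_i=\frac32\beta(1-3^{-i})$ satisfy $e_{i+1}=\beta+e_i/3$ and $e_{k+1}=3$. By induction, $\lambda(A_i)\le CN^{-e_i}$ for $i\le k$, and the expectation in (b) for $B_{k+1}$ is at most $C(\eta_N+\sqrt\delta)N^{-3}$. Here and in the next display the constants do not depend on $\delta$.

Count the arrows of $B_{k+1}$ at times $|n|\le(L+1)N^2$ such that the arrow or the following $N^2$ steps meet $[-LN,LN]$. Those following steps are independent of the arrow and of its membership in $B_{k+1}$, and $EM_{N^2}\le2\sigma N$. By stationarity, the expected count is at most
\[
CN^2\,E\big[2LN+1+|\xi_{0,0}|+4\sigma N;\ \hbox{the arrow from the origin is in }B_{k+1}\big]\le C'(\eta_N+\sqrt\delta).
\]

Suppose the count is zero, and let $f$ start at a rescaled time $s\in[-T,T]$. During $[s,s+\delta']$, take its first arrow in $B_1$, then its first later arrow in $B_2$, and so on for as long as possible, up to $B_k$. These are the exceptional steps. Let $s'$ be the time at which the last one ends, with $s'=s$ if there is none. By (a), $f$ oscillates by at most $2\e$ before and between these steps. After $s'$ it stays within $\e$ of $f(s')$, either up to time $s+\delta'$ or until it begins an arrow of $B_{k+1}$. In the latter case it lies on one side of $[-L,L]$ from then until $s+\delta'$. In both cases
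\begin{equation}\label{flat}
|\tanh f(t)-\tanh f(s')|\le2\e\qquad\hbox{for }s'\le t\le s+\delta'.
\end{equation}

\emph{The rest of the path.} Put $\Delta=\delta/4$. For each integer $j$ with $|j\Delta|\le L+1$, let $Z_j$ be the set of sites at time $\lceil j\Delta N^2\rceil$ reached by paths at least $\Delta N^2$ steps old. It is independent of later arrows and has density $O(1/N)$, with constants now depending on $\delta$. By Kolmogorov's inequality, the expected number of sites of $Z_j$ outside $[-RN,RN]$ whose paths meet $[-LN,LN]$ by time $(L+1)N^2$ is at most
\[
\frac CN\sum_{|x|>RN}\frac{N^2}{(|x|-LN)^2}=O\Big(\frac1{R-L}\Big).
\]
To each site of $Z_j$ inside $[-RN,RN]$, associate the point $z\in\{-R,-R+\frac1m,\dots,R\}\times\{j\Delta\}$ nearest to it after rescaling. By $(C_1)$ and a union bound over neighboring pairs, the expected number of these sites whose paths do not merge with $\pi^N_z$ within time $\Delta$ is $O(R/m)$ for large $N$.

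Choose the integers $R$ and then $m$ so that all these expectations add up to less than $\delta$. The path $f$ passes through some $Z_j$ with $s+\Delta\le j\Delta\le s+2\Delta$. We thus obtain a finite set $D\subset\Q^2$ such that, with probability at least $1-\delta$, every $f$ satisfies one of the following:
\begin{itemize}
\item[(i)] from time $s+\delta$ on, it equals some $\pi^N_z$, $z\in D$, that starts in $[s,s+\delta]$;
\item[(ii)] it avoids $[-L,L]$ during $[s+\delta,L+1]$.
\end{itemize}

\emph{Conclusion.} By compactness of $\W$, with probability tending to $1$ as $\delta\to0$, $\tanh\pi$ oscillates by at most $\e$ on every subinterval of $[-L-1,L+1]$ of length $2\delta$, for all $\pi\in\W$. Also $\pi_z^N\to\pi_z$ for $z\in D$. In case (i), (\ref{flat}) now shows that the part of $f$ after $s'$ is within $C\e$ of $\pi_z$. In case (ii), it is within $C\e$ of one of the constant paths $\pm\infty$ started at $s'$. Let $N\to\infty$ and then $\delta\to0$. \qed

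\pf{Theorem~\ref{crit}}
The first limit holds because $\W$ is compact and the $\pi_z$, $z\in\Q^2$, are dense in it.

For the second, let $T$ be a large integer. A path starting after $T$ is within $2/(1+T)$ of a web path from the same point. A path starting before $-T$ is within $2/(1+T)$ of its restriction to $[-T,\infty]$. This holds for both $d$ and $d_F$, so we need only consider starting times in $[-T,T]$.

If $k=0$, Lemma~\ref{tame} is the assertion. In general, let $f$ be $\e$-tame and let $\pi\in\W$ be close to its final part. Collapse each stretch before or between the exceptional steps to a point, and make these steps horizontal, at the starting time of $\pi$ and with the last one ending at its starting point. Replace the final part by $\pi$. The result lies in $\W_k$. Since $\W$ is compact, its $d_F$-distance from $f$ tends to $0$ with $\e$, uniformly in $f$. \qed

From now on the $\xi_{x,n}$ are independent, and the differences between possible values of $\xi$ generate $\Z$. Every nonconstant lattice law takes this form after multiplication by a constant; the simple random walk becomes $\xi=\pm1/2$. Integrability of $\xi$ is still assumed, to make the sets of paths compact.

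\begin{teo}\label{sharp}
There is a sequence $b_N>0$ such that the set of all lattice paths, rescaled by $(x,n)\mapsto(x/b_N,n/N^2)$ and closed in $\Pi$, converges in distribution in $\h$ to the standard Brownian web, if and only if
\begin{equation}\label{iff}
E\xi=0\qquad\hbox{and}\qquad\lim_{y\to\infty}y^3P(|\xi|>y)=0 .
\end{equation}
In that case one can take $b_N=\sigma N$.
\end{teo}

In particular a finite third moment suffices, but it is not necessary, as the example $q(y)\sim y^{-3}/\log\log y$ shows.

We verify $(I_1)$ in a form that allows random starting points, which Section~3 will need. Let $z^1,\dots,z^m$ be sites whose time coordinates are stopping times and whose positions are known at those times. Define \emph{driving walks} $S^1,\dots,S^m$ as follows. The step of $S^l$ is the step of the path from $z^l$ if that path has started and has not met a path of smaller label. Otherwise it is an auxiliary independent copy of $\xi$. Distinct labels use distinct arrows, so the $S^l$ are independent walks with steps independent of the past.

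\begin{lem}\label{fdd}
If $E\xi=0$ and $\sigma^2<\infty$, then $(C_1)$ holds. Suppose moreover that under the scaling $(x/w,n/w^2)$, $w\to\infty$, the $z^l$ and $S^l$ converge jointly in distribution to distinct points and to Brownian motions independent of these points. Then the paths from the $z^l$ and their merging times converge, jointly with the $z^l$, to those of coalescing Brownian motions from the limit points. In particular $(I_1)$ holds.
\end{lem}

\pf{Lemma~\ref{fdd}}
Let $\phi$ be the characteristic function of $\xi$. Then $cu^2\le1-|\phi(u)|^2\le\sigma^2u^2$ on $[-\pi,\pi]$. Let $g_n(x)$ be the expected number of visits to $x$ up to time $n$ by the difference of two independent walks from $0$. Fourier inversion gives $g_n(0)\ge c\sqrt{n+1}$ and
\[
g_n(0)-g_n(1)\le\frac1{2\pi}\int_{-\pi}^\pi\frac{1-\cos u}{1-|\phi(u)|^2}\,du<\infty .
\]
Walks from $0$ and $1$ meet by time $n$ with probability at least $g_n(1)/g_n(0)$. This proves $(C_1)$.

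Let the $l$th \emph{free path} start at $z^l$ and use the increments of $S^l$. We may assume that the rescaled free paths converge almost surely, locally uniformly. Let $\tau^w$ be the rescaled first time at which two given free paths occupy the same site, and let $\tau$ be the first meeting time of their limits. Clearly $\liminf\tau^w\ge\tau$. The first lattice time at which both have started and are within rescaled distance $\e$ has upper limit at most $\tau$. By $(C_1)$ and the strong Markov property, they meet within a further time $\sqrt\e$, except with probability $O(\e^{3/4})$. So $\tau^w\to\tau$ in probability.

The limiting meeting times of different pairs are almost surely distinct. In both the discrete and the continuous system, the coalescing paths are obtained by going through these times in increasing order: if neither of the two free paths has been discarded, discard the one with the larger label and continue along the other. The convergence follows, and Donsker's theorem then gives $(I_1)$. \qed

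\pf{Theorem~\ref{sharp}}
Since $\alpha_1=3$, (\ref{iff}) gives $(J_0)$ and $\sigma^2<\infty$. Sufficiency follows from Lemma~\ref{fdd} and Theorem~\ref{crit}.

Conversely, assume convergence. The union of a compact family in $\h$ is compact in $\Pi$. Hence the rescaled path $S$ from the origin is tight, and any joint limit with the whole collection is the web path from the origin. So $S$ converges to Brownian motion. Comparing the two normalizations of $S_{\lfloor cN\rfloor^2}$ gives $b_{\lfloor cN\rfloor}/b_N\to c$ for every $c>0$. Thus $b_N$ is regularly varying of index $1$; in particular $b_N=N^{1+o(1)}$ and $b_{N+1}/b_N\to1$.

An arrow longer than $b_N$ with tail in $[0,b_N]\times[0,N^2]$ gives a rescaled path that starts in $[0,1]^2$ and moves by more than $1$ in time $N^{-2}$. By tightness, the probability of this tends to $0$. The arrows are independent, so
\[
N^2b_N\,q(b_N)\to0 .
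\]
Therefore $q(y)\le y^{-3+o(1)}$, and the variance is finite. The law of large numbers gives $E\xi=0$, and the central limit theorem gives $b_N\sim\sigma N$. The last display and the monotonicity of $q$ now give (\ref{iff}). \qed

\section{Convergence to the Decorated Webs}

We keep the independent arrows of Theorem~\ref{sharp}.

\begin{teo}\label{phase}
Suppose that $E\xi=0$ and $P(\pm\xi>y)\sim c_\pm y^{-\alpha}$ as $y\to\infty$, where $c_\pm>0$ and $2<\alpha\le3$. Let $k\ge1$ be determined by $\alpha_{k+1}<\alpha\le\alpha_k$. Then $X_N$ converges in distribution in $\h_F$,
\[
\hbox{to }\ \W_k\ \hbox{ if }\alpha<\alpha_k,\qquad\hbox{and to }\ \W_k^*\ \hbox{ if }\alpha=\alpha_k .
\]
\end{teo}

Conditions $(I_1)$, $(C_1)$ and $(J_k)$ hold, so Theorem~\ref{crit} limits the number of jumps to $k$. It remains to find which sequences of jumps occur. Paths that have made $i$ long jumps turn out to be spaced at distances of order
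\[
w_i=N^{\alpha(1-3^{-i})/2}.
\]
Note that $w_0=1$, $w_i^3=N^\alpha w_{i-1}$, $w_{i-1}=o(w_i)$ and $w_i^2N^{-\alpha}\to0$. Also $w_k=N$ if $\alpha=\alpha_k$, and $w_k=o(N)$ if $\alpha<\alpha_k$.

For a pattern $U$ of length $i$, let $A^U$ be the set of sites that some lattice path reaches after making steps $Nu_1,\dots,Nu_i$ with $u\in U$. The steps must occur in this order but need not be consecutive. For $i=0$, this set is $\emptyset$ or $\Lat$. For $i\ge1$, let $B^U$ be the set of arrows whose step $Ny$ and tail satisfy ``tail $\in A^{U_y}$''. Then $A^U$ consists of the sites on paths from heads of $B^U$.

We also define subsets with finite memory, which we call \emph{$R$-clean}. For $i=0$, put $A^{U,R}=A^U$. For $i\ge1$, define $B^{U,R}$ like $B^U$, using $A^{U_y,R}$. Let $A^{U,R}$ be the set of sites reached from a head of $B^{U,R}$ by a path that has between $w_i^2/R$ and $Rw_i^2$ steps and stays within $R^2w_i$ of that head. All these sets are stationary and adapted. We write $o_R(1)$ for a quantity that vanishes as $N\to\infty$ and then $R\to\infty$.

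\begin{lem}\label{pois}
For $i\ge1$ and patterns $U,U^1,\dots,U^p$ of length $i$, the following hold.
\begin{itemize}
\item[(a)] $w_i^3\lambda(B^U)\to\Lambda_i(U)$ and $w_i^3\lambda(B^U\setminus B^{U,R})=o_R(1)$.
\item[(b)] Rescale by $(x/w_i,n/w_i^2)$, and let $Q_1,\dots,Q_p$ be disjoint bounded rectangles. Let $\Xi_N$ consist of the heads of $B^{U^j}$ that fall in $Q_j$, $j\le p$. Then $\Xi_N$ converges in distribution to a Poisson process with intensity $\ell(z)=\sum_j\Lambda_i(U^j)1_{Q_j}(z)$. Jointly with this, the paths from $\Xi_N$ and from finitely many deterministic points, and their merging times, converge to those of an independent web.
\item[(c)] $w_i\lambda(A^U)\to\Theta_i(U)$ and $w_i\lambda(A^U\setminus A^{U,R})=o_R(1)$.
\end{itemize}
\end{lem}

\pf{Lemma~\ref{pois}}
Statement (c) is trivial for $i=0$. We assume it for $i-1$, prove all three statements for $i$, and write $w=w_i$.

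(a) An arrow is independent of the past, so
\[
\lambda(B^U)=\sum_vP(\xi=v)\,\lambda(A^{U_{v/N}}),
\]
and likewise for $B^U\setminus B^{U,R}$. There are finitely many sections $U_y$, and $N^\alpha P(\xi\in NI)\to\nu(I)$ for intervals $I$ away from $0$. Now use (c) for $i-1$ and $w^3=N^\alpha w_{i-1}$.

(b) We need a second moment bound. Two distinct sites at the same time can both belong to $Z^n$ only by way of paths with no arrow in common. The van den Berg--Kesten--Reimer inequality \cite{Re} says that, for a product measure, two events occur on disjoint sets of coordinates with probability at most the product of their probabilities. Applying it in finite windows and passing to the limit, we get from (\ref{dens})
\begin{equation}\label{L2}
E|Z^n\cap I|^2\le C\big(1+|I|/\sqrt{n+1}\big)^2
\end{equation}
for every horizontal interval $I$.

Fix a bounded rectangle $Q=I\times[t,t']$. Given the past, the expected number of arrows of $B^U$ from time $n$ with heads in $wI$ is
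\[
h_n=\sum_vP(\xi=v)\,\big|A^{U_{v/N}}\cap\big((wI-v)\times\{n\}\big)\big| .
\]
We claim that
\begin{equation}\label{comp}
\sum_{tw^2\le n\le t'w^2}h_n\to\Lambda_i(U)\,|Q|\qquad\hbox{in }L^1 .
\end{equation}
The means converge by (a). Replacing each set $A^{U_y}$ by its $R$-clean subset changes the sum by $o_R(1)$ in $L^1$, also by (a). The modified $h_n$ are independent at lags greater than $C_Rw_{i-1}^2$. By (\ref{L2}) and Minkowski's inequality, their $L^2$ norms are at most $C_RN^{-\alpha}w/w_{i-1}=C_Rw^{-2}$. (For $i=1$ they are deterministic.) The variance of their sum is therefore $O(w^2w_{i-1}^2w^{-4})$, which tends to $0$. This proves (\ref{comp}).

Label the deterministic starting points first, and then the points of $\Xi_N$ in order of time. Form the driving walks $S=(S^1,\dots,S^m)$ for the first $m$ labels. Delete from $\Xi_N$ the heads of arrows used by these walks. The probability that anything is deleted, and the resulting change in (\ref{comp}), are both $O(mw^2N^{-\alpha})=o(1)$.

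Let $g\ge0$ be a step function on the plane, and let $\psi$ be a compactly supported $\R^m$-valued step function of time. For an unused arrow $e$, let $G_e$ be the value of $g$ at its rescaled head if $e$ contributes to $\Xi_N$, and $0$ otherwise. Put $p_e=E[1-e^{-G_e}\mid\hbox{past}]$ and $Y_n=\psi(n/w^2)\cdot(S_{n+1}-S_n)/w$. Given the past, $Y_n$ and the $G_e$ in row $n$ are independent. So the partial products over $n$ of
\[
\frac{e^{\mathrm iY_n}}{Ee^{\mathrm iY_n}}\prod_{e\ \mathrm{in\ row}\ n}\frac{e^{-G_e}}{1-p_e}
\]
form a martingale of mean $1$. We have $\max p_e=O(N^{-\alpha})$, and (\ref{comp}) gives $\sum p_e\to\int(1-e^{-g})\ell\,dz$ in probability. Stop the martingale just before the running sum of the $p_e$ would exceed this limit plus one. The stopped martingale is uniformly bounded, and stopping occurs with vanishing probability. Hence
\[
E\exp\Big(\mathrm i\sum_nY_n-\sum_{z\in\Xi_N}g(z)\Big)\to\exp\Big(-\frac{\sigma^2}2\int|\psi|^2dt-\int(1-e^{-g})\,\ell\,dz\Big).
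\]
Thus $\Xi_N$ and $S$ converge to a Poisson process and an independent Brownian motion. Since $m$ is arbitrary, Lemma~\ref{fdd} gives (b).

(c) A site of $A^U\setminus A^{U,R}$ lies on a path from a head of $B^U$, and one of four things happens.
\begin{itemize}
\item The arrow is not in $B^{U,R}$. By (a) and (\ref{flow}), such sites have intensity $o_R(1)/w$.
\item The path has fewer than $w^2/R$ steps. By (a), the intensity is $O(R^{-1})/w$.
\item It has more than $Rw^2$ steps. By (\ref{dens}), the intensity is $O(R^{-1/2})/w$.
\item It has at most $Rw^2$ steps and moves further than $R^2w$. By (a) and Kolmogorov's inequality, the intensity is $O(R^{-2})/w$.
\end{itemize}
This proves the second assertion.

For the first, let $K_{N,R}$ count the sites of $[0,w)\times\{0\}$ on paths from those heads of $B^U$ that lie, after rescaling, in $[-R^2,R^2]\times[-R,-1/R]$. The last three estimates above give $w\lambda(A^U)=EK_{N,R}+o_R(1)$. For fixed $R$, the count $K_{N,R}$ converges in distribution by (b) and is bounded in $L^2$ by (\ref{L2}). So its mean converges to the mean of the corresponding count for the web. As $R\to\infty$, the latter increases to $\theta\Lambda_i(U)^{1/3}$ by (\ref{theta}). \qed

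\pf{Theorem~\ref{phase}}
If $\alpha=\alpha_k$, let $H$ be as in Proposition~\ref{casc}. If $\alpha<\alpha_k$, let $H=\Q^2\times(\Q\setminus\{0\})^k$. In both cases $H$ is countable and independent of $\W$, and the claimed limit is the closure $\mathcal V$ of $\{\gamma_h:h\in H\}$.

A \emph{box} is a set $V=Q\times U$, where $Q$ is a bounded open rational rectangle and $U$ is a product of $k$ bounded open rational intervals away from $0$. Say that $V$ is \emph{realized} if some head of $B^U$, rescaled by $(x/N,n/N^2)$, lies in $Q$. Say that it is \emph{cleanly realized} if some head of $B^{U,R}$ does.

\emph{The coupling.} We claim that there is an admissible coupling in which, for every box $V$,
\begin{equation}\label{match}
\begin{split}
&P(V\hbox{ is realized but does not meet }H)\to0,\\
&P(V\hbox{ meets }H\hbox{ but is not cleanly realized})=o_R(1).
\end{split}
\end{equation}

Let $\alpha=\alpha_k$, so that $w_k=N$. A finite union of boxes can be written as $\bigcup Q_j\times U^j$ with disjoint rectangles $Q_j$. By Lemma~\ref{pois}(b), the event that none of these boxes is realized has limiting probability (\ref{void}), and it is asymptotically independent of any finitely many $\pi_z^N$. By inclusion--exclusion, the indicators of realized boxes converge, jointly with the $\pi^N_z$, to the indicators of boxes meeting $H$. Apply Skorokhod's theorem to this countable family. Together with Lemma~\ref{pois}(a), this gives (\ref{match}).

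Let $\alpha<\alpha_k$. Every box meets $H$, and $\Lambda_k(U)>0$. Since $w_k=o(N)$, for any fixed $K$ the unscaled rectangle corresponding to $Q$ eventually contains one of size $Kw_k\times Kw_k^2$. By Lemma~\ref{pois}(a),(b), $V$ is cleanly realized with probability at least $1-e^{-K^2\Lambda_k(U)}-K^2o_R(1)$. As $K$ is arbitrary, (\ref{match}) holds in any admissible coupling.

\emph{Every curve of $\mathcal V$ is close to $X_N$.} By compactness of $\mathcal V$, it suffices to treat each $\gamma_h$, $h=(z,u)\in H$, in a measurable enumeration of $H$. Choose a small box containing $h$. With probability close to $1$, it belongs to a fixed finite family, and so by (\ref{match}) it is cleanly realized for large $R$ and $N$.

Since $w_{k-1}=o(N)$, this gives a rescaled lattice path $f$ that begins with $k$ steps close to $u_1,\dots,u_k$, separated by stretches of vanishing duration and displacement. The last of these steps ends near $z$. So this part of $f$ is close to the horizontal part of $\gamma_h$.

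By Lemma~\ref{tame}, $f$ is $\e$-tame with probability tending to $1$. In a bounded time interval, a nonexceptional step changes $\tanh f$ by $O(\e)+o(1)$. For small $\e$, the $k$ long steps must therefore be the exceptional ones. The rest of $f$ is thus within $\e$ of a web path starting near $z$. By (W), it is close to $\pi_z$ when the box and $\e$ are small. Hence $d_F(\gamma_h,X_N)\to0$ in probability.

\emph{Every curve of $X_N$ is close to $\mathcal V$.} For $\alpha<\alpha_k$ this is Theorem~\ref{crit}, so let $\alpha=\alpha_k$. As in the proof of that theorem, we need only consider $\e$-tame paths $f$ starting in $[-T,T]$. Fix $\eta>0$. If $f$ has fewer than $k$ exceptional steps, or one of them changes $\tanh f$ by at most $\eta$, then for small $\e$ it is within $O(\eta)$ of $\W_{k-1}$. This set lies in $\mathcal V$ by Remark~\ref{incl}.

Otherwise, all $k$ exceptional steps are longer than $\eta$ and meet $[-L,L]$, where $L$ is chosen with $1-\tanh L<\eta$. Consider the pattern
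\[
U(M)=\{u:\ \min_j|u_j|>\eta,\ \max_j|u_j|>M\}.
\]
By Lemma~\ref{pois}(c) and $N^3=N^\alpha w_{k-1}$, the expected number of arrows of $B^{U(M)}$ that meet the rescaled region $[-L,L]\times[-T-1,T+1]$ has upper limit at most
\[
C_T\int(2L+|y|)\,\Theta_{k-1}(U(M)_y)\,\nu(dy).
\]
This tends to $0$ as $M\to\infty$, by repeated use of dominated convergence in (\ref{rec}). So, outside an event of arbitrarily small probability, all exceptional steps of all the remaining paths have length at most $M$.

For such a path, let $h_f$ record the head of the last exceptional step and the $k$ exceptional increments. Then $h_f$ lies in a fixed compact subset $\mathcal K$ of $\R^2\times(\R\setminus\{0\})^k$. Cover $\mathcal K$ by finitely many small boxes. A box containing $h_f$ is realized, so by (\ref{match}), with probability tending to $1$, it contains a point $h=(z,u)$ of $H$.

The exceptional steps lie in a bounded region, so the stretches before and between them have displacement $O(\e)$. The initial part of $f$ is therefore close to the horizontal part of $\gamma_h$. The rest of $f$ is within $\e$ of a web path starting near $z$. Only finitely many points of $H$ lie near $\mathcal K$, so (W) applies to them uniformly. Taking the boxes and $\e$ small, we conclude that with probability close to $1$ every such $f$ is within $\eta$ of $\mathcal V$.

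The two inclusions show that the Hausdorff distance between $X_N$ and $\mathcal V$ tends to $0$ in probability. \qed

\begin{rmk}\rm
Theorems~\ref{sharp} and~\ref{phase} together identify the limit for two-sided power tails of every index $\alpha>2$. Without any regularity of the tail, Theorem~\ref{crit} still bounds the number of jumps whenever $E|\xi|^{2+\e}<\infty$ for some $\e>0$, because $(J_k)$ then holds for large $k$.
\end{rmk}

\end{document}
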